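\documentclass{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newcommand{\om}{\omega}
\newcommand{\al}{\alpha}
\newcommand{\e}{\varepsilon}
\newcommand{\lam}{\lambda}
\newcommand{\les}{\lesssim}
\newcommand{\gtr}{\gtrsim}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cZ}{\mathcal Z}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Relaxation in the De Gregorio model]{On the density of relaxing solutions of the De Gregorio model at critical regularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

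\begin{document}

\begin{abstract}
We study the long time behavior of the De Gregorio model $\om_t+u\om_x=u_x\om$ on the circle for data with mean zero. Simulations of Jia, Stewart and \v Sver\'ak suggest that generic smooth solutions converge to a ground state $-m\sin(x-x_0)$. We prove that this convergence holds, in $L^p$ for all $p<\infty$ and with $m>0$, on a set of smooth data that is open in $C^1$ and dense in the scaling-critical norm $B^{3/2}_{2,\infty}$, and hence in the Zygmund norm. There is no restriction on size, symmetry or the number of zeros. A solution with simple zeros relaxes if only one zero is stretched for all time, and the main step is to show that two zeros cannot both have this property on an open set of data. The proof uses a Harnack inequality for the flow map and a comparison of two exponentially close solutions. Density in the smooth topology remains open.
\end{abstract}

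\maketitle

\section{Introduction}

Constantin, Lax and Majda \cite{CLM} introduced the equation $\om_t=\om H\om$, with $H$ the Hilbert transform, as a model of vortex stretching in the three-dimensional Euler equations, and showed that it forms singularities. De Gregorio \cite{DG} restored the advection and obtained
\begin{equation}\label{eq:DG}
\om_t+u\om_x=u_x\om,\qquad u_x=H\om=\frac1{2\pi}\,\mathrm{p.v.}\!\int\om(y)\cot\frac{x-y}2\,dy .
\end{equation}
We work on $S^1=\mathbb R/2\pi\mathbb Z$, and $\om$ and $u$ always have mean zero. The functions $-m\sin n(x-x_0)$ are steady. Those with $n=1$ and $m>0$ are the \emph{ground states}.

On the line, smooth solutions of \eqref{eq:DG} can blow up \cite{CHH}. On the circle, computations indicate that they are global \cite{OSW}. Jia, Stewart and \v Sver\'ak \cite{JSS} observed much more: generic smooth solutions appear to converge to a ground state. They proved this for data $C^2$-close to a ground state. Lei, Liu and Ren \cite{LLR} gave another stability proof and obtained global solutions for vorticity of one sign. Chen \cite{Chen} proved global regularity for odd data with one sign on a half period, under a weighted integrability condition. He also showed that such data can blow up if they are only in $C^\al\cap H^s$ with $\al<1$, $s<3/2$; see \cite{EJ} for earlier H\"older singularities. Hou, Qin and Song \cite{HQS2} treat this symmetry class for a range of advection strengths. The states with $n\ge2$ are unstable, by work of Guo and Jiu \cite{GJ} for $n=2$ and Pascual-Caballo \cite{PC} for all $n$.

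This paper is about the generic statement for large data. Its main difficulty does not appear near a ground state or in Chen's class. A general datum has many zeros at which the flow expands, and they compete for the length of the circle. The competition can last forever, as it does for $\sin nx$, and the solutions for which it does are not known. We have to show that all of them are exceptional without being able to describe them.

\subsection{Main results}
Let $X(t,\al)$ be the flow of $u$. We call a label $\al$ \emph{active} at time $t$ if $u_x(t,X(t,\al))\ge0$, and a \emph{survivor} if it is active for all $t\ge0$. By Lemma \ref{lem:particle}, the set of active labels decreases in time, and every survivor is a zero of $\om_0$. By compactness, a global solution has at least one survivor. We call $\om_0$ \emph{nondegenerate} if it is smooth and all its zeros are simple.

The first two theorems prepare the third, which is our main result.

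\begin{thm}\label{thm:global}
Every smooth $\om_0$ with mean zero gives a global smooth solution of \eqref{eq:DG}. If $\om_0$ is nondegenerate, then $\sup_{t\geq0}\|\om(t)\|_{L^\infty}<\infty$.
\end{thm}

\begin{thm}\label{thm:criterion}
Suppose that $\om_0$ is nondegenerate and has exactly one survivor $\al_*$. Then $m=-\om_0'(\al_*)>0$, the limit $x_\infty=\lim_{t\to\infty}X(t,\al_*)$ exists, and
\[
\om(t)\to-m\sin(\cdot-x_\infty)\quad\text{in $L^p$ for every }p<\infty .
\]
\end{thm}

Let $\cG$ be the set of data in Theorem \ref{thm:criterion}. A nondegenerate datum belongs to $\cG$ exactly when, at some time, $H\om\ge0$ at only one zero of $\om$. For functions with mean zero we use the norm of $B^{3/2}_{2,\infty}$,
\[
\|w\|_*=\sup_{y\neq0}\,|y|^{-1/2}\|w'(\cdot+y)-w'\|_{L^2}.
\]

\begin{thm}\label{thm:dense}
In the space of smooth functions with mean zero, $\cG$ is open for the $C^1$ norm and dense for $\|\cdot\|_*$.
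\end{thm}

The norm $\|\cdot\|_*$ scales like $C^1$ and $H^{3/2}$. It dominates the Zygmund norm and all the norms $C^\al$, $H^s$ with $\al<1$, $s<3/2$, so it lies at the threshold found in \cite{Chen}. Below this threshold, a small perturbation can have an arbitrarily large slope at a single scale. At the threshold this is impossible, and our perturbations act only after a very long time.

\begin{cor}\label{cor:generic}
Let $\mathcal B$ be the completion of the smooth functions with mean zero under $\|\cdot\|_*$. For a residual set of $\om_0\in\mathcal B$ the solution is global, and there are times $T_n\to\infty$ and ground states $\Omega_n$ such that
\[
\sup_{T_n\le t\le nT_n}\|\om(t)-\Omega_n\|_{L^2}<\tfrac1n\|\Omega_n\|_{L^2}.
\]
\end{cor}

Theorem \ref{thm:dense} falls short of the full picture in \cite{JSS} in two respects. We do not prove that $\cG$ is dense in $C^\infty$, and we obtain convergence in $L^p$ rather than in $H^s$ for $s<3/2$.

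\subsection{Connection with earlier methods}
The complex variable $u_x-i\om$ goes back to \cite{CLM}. The positivity of the force $F$ in Lemma \ref{lem:F}, and the Ermakov--Pinney form of the Lagrangian equation, are due to Bauer, Kolev and Preston \cite{BKP} for a related model. Hou, Qin and Song \cite{HQS1,HQS2} use the resulting convexity of an inverse power of the Jacobian, and \cite{HQS2} also uses a moment of the inverse vorticity. Our Harnack inequality is modeled on distortion estimates for maps with negative Schwarzian derivative \cite{MS}.

\medskip
\noindent\textbf{Organization of the paper.} Section \ref{sec:idea} outlines the proofs, and Section \ref{sec:lag} collects the basic identities. Section \ref{sec:harnack} proves the Harnack inequality. Section \ref{sec:global} deduces Theorem \ref{thm:global} and a decay estimate. Theorems \ref{thm:criterion} and \ref{thm:dense} are proved in Sections \ref{sec:criterion} and \ref{sec:dense}. Section \ref{sec:end} contains concluding remarks, and two technical proofs are in the Appendix.

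\section{Main ideas and outline of the proofs}\label{sec:idea}

\subsection{Distortion of the flow}
Since $\om\circ X=\om_0X_\al$, large vorticity near a zero requires a narrow peak of $X_\al$. We show that such a peak makes $u_x$ strongly concave. This forces nearby labels to stop being active. Thus $X_\al$ has bounded distortion between two active labels, as long as the vorticity between them has a small time integral. The finite length of the circle then bounds $\om$.

\subsection{The one-point relaxation criterion}
With one survivor, $h=u_x-i\om$ eventually winds once around the origin. The finite part of $\int dx/(|h|-u_x)$, corrected by derivatives of $u$ at the survivor, is then a Lyapunov functional.

\subsection{Density}
Suppose that two zeros survive for all data in a ball of $\|\cdot\|_*$. We can flatten these zeros into two intervals where $\om_0=0$, and every point of both intervals must survive. This forces $\int_T^\infty\|u\|^2_{\dot H^{1/2}}dt$ to be as small as $T^{-3}$, up to logarithms. The same holds after we insert a small positive bump in one interval.

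Next we place an exponentially smaller negative bump beside the positive one. It has no visible effect up to time $T$. Since the other interval still survives, the strain there at time $T$ bounds all future motion. The rest of the solution is therefore frozen up to time $T^{5/2}$. During this period the two bumps amplify each other, and they grow beyond the a priori bound. This is the contradiction.

\section{Lagrangian identities}\label{sec:lag}

We use the following local theory; see \cite{OSW,BKP} and \cite[Section 3]{HQS2}. Each $\om_0\in H^1$ has a unique maximal solution in $C([0,T);H^1)$. It depends continuously on $\om_0$ in this space on compact time intervals, keeps any higher Sobolev regularity, and can be continued as long as $\om$ is bounded.

The value of a function at a label $\al$ means its value at $X(t,\al)$, and a dot or $D_t$ denotes the derivative along trajectories. We assume $\om_0\not\equiv0$ and set
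\begin{gather*}
f=u_x,\qquad h=f-i\om,\qquad J=X_\al,\qquad \Theta=\int_0^tJ\,ds,\qquad \rho=J/\Theta,\\
M=\|\om\|_{L^\infty},\qquad N=\|u\|_{\dot H^{1/2}},\qquad E(t)=\int_t^\infty N^2ds,\\
K=1+\int_0^tM\,ds,\qquad L=\log(e+t),\qquad Q=K^2+L .
\end{gather*}
Then $\dot J=fJ$, $\om=\om_0J$ and $\dot\rho=\rho(f-\rho)$. The slope $\om_x$ is conserved at each zero.

Write $u=2\Re\sum_{k\ge1}c_ke^{ikx}$, put $c_0=0$, and define
\[
T_n=\sum_{k\ge n}c_ke^{ikx},\qquad S_n=\sum_{k\ge n}(k-n)c_ke^{ikx}.
\]
Thus $T_n=S_{n-1}-S_n$, and $h=2iS_0$ extends holomorphically to the disc and vanishes at its center. Introduce
\[
V=\big(\sqrt{4n-2}\,e^{-inx}T_n\big)_{n\ge1}\in\ell^2,\qquad
\tilde V=\big(2\sqrt\nu\,e^{-i\nu x}T_{\lceil\nu\rceil}\big)_{\nu>0}\in L^2(0,\infty),
\]
and
\[
F=\|V\|^2=\|\tilde V\|^2,\qquad \sigma=\sum_{n\ge1}|S_n|^2,\qquad G=24\sum_{n\ge1}n|S_n|^2=6\|V_x\|^2+12\sigma .
\]
Inner products are conjugate linear in the first argument.

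\begin{lem}\label{lem:F}
We have $\dot h=\frac12h^2-F$. For smooth solutions,
\begin{equation}\label{eq:gram}
F_{xx}+\tfrac12|h_x|^2=6\|\tilde V_x\|^2=G+|h|^2-F,\qquad
\Im\langle V,V_x\rangle=\tfrac14|h|^2+2\sigma-\tfrac12F .
\end{equation}
Moreover $N^2\les F(x)$ for every $x$. The average of $h$ between $x$ and $x'$, as a function of $x'\in[x-2\pi,x+2\pi]$, has BMO seminorm $\les F(x)^{1/2}$.
\end{lem}

The proof is in the Appendix. We recall that the averages of a BMO function over two subintervals of relative length at least $\eta$ differ by at most $C\log(2/\eta)$ times its seminorm. Differentiating the equation for $h$ gives
\begin{equation}\label{eq:jets}
\begin{aligned}
&\dot f=\tfrac12(f^2-\om^2)-F,\qquad D_tf_x=-\om\om_x-F_x,\qquad (D_t+f)\om_{xx}=\om f_{xx}+\om_xf_x,\\
&(D_t+f)f_{xx}=\tfrac12f_x^2-\tfrac12\om_x^2-\om\om_{xx}-6\|\tilde V_x\|^2 .
\end{aligned}
\end{equation}

\begin{lem}\label{lem:particle}
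Along every trajectory the following hold.
\begin{enumerate}
\item[(a)] If $f(t)\ge0$, then $f(s)>0$ for $s<t$. Also $f\le2\rho$.
\item[(b)] $\int|\om|\,dt\le2\pi$.
\item[(c)] If $f(s)\le\kappa|\om(s)|$ with $\kappa\ge1$, then $|\om(t)|\les\kappa^2\min(|\om(s)|,(t-s)^{-1})$ for $t>s$.
\end{enumerate}
\end{lem}

\begin{proof}
For $y=1/J$ we have
\begin{equation}\label{eq:convex}
\ddot y=(\tfrac12|h|^2+F)y,\qquad D_t^2\sqrt y=(\tfrac14\om^2+\tfrac12F)\sqrt y .
\end{equation}
Since $F>0$ and $\dot y=-fy$, the first claim follows. If $f(t)>0$, convexity of $\sqrt y$ gives $J(s)\le J(t)(1+\frac12f(t)(t-s))^{-2}$, so $\Theta\le2J/f$.

For (b) and (c) we may assume $\om\ne0$. Part (b) follows from $D_t\operatorname{arccot}(f/|\om|)=|\om|(\frac12+F/|h|^2)$. For (c), let $R=|h|^2/|\om|\ge|\om|$. Then $\dot R=-2Ff/|\om|$ and $D_t^2|\om|^{-1}\ge R/2$. If $f(s)\le0$, then $R$ increases after time $s$, so
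\[
|\om(t)|^{-1}\ge|\om(s)|^{-1}+\tfrac14|\om(s)|(t-s)^2\ge t-s .
\]
If $f(s)>0$, then $|\om(s)|\le|\om|\le R\le2\kappa^2|\om(s)|$ while the label is active. The bound on $D_t^2|\om|^{-1}$ shows that this lasts at most a time $2/|\om(s)|$. After that the first case applies.
\end{proof}

The next lemma is also proved in the Appendix.

\begin{lem}\label{lem:stab}
If $\om_0$ is Lipschitz, then
\[
\log(e+\|\om\|_{H^1})\les Q,\qquad \|h\|_{L^\infty}\les\big(M+(1+t)^{-2}\big)Q,
\]
with constants depending on $\|\om_0'\|_{L^\infty}$. Any two $H^1$ solutions satisfy
\[
\frac d{dt}\|u^1-u^2\|_{L^2}\les\big(\|h^1\|_{L^\infty}+\|h^2\|_{L^\infty}\big)\|u^1-u^2\|_{L^2}.
\]
\end{lem}

\section{A Harnack inequality for the Jacobian}\label{sec:harnack}

All constants in this section are absolute.

\begin{prop}\label{prop:harnack}
There are $\e_0,C_0>0$ with the following property. Let $\om$ be an $H^1$ solution on $[0,t_1]$. Let $I$ be a closed interval of labels with center $\al_0$ and $|I|\le\pi$, whose endpoints are active at $t_1$. Put $d(\al)=\operatorname{dist}(\al,\partial I)$. Suppose that $\om_0$ is smooth in the interior of $I$ and that, for some $B>0$,
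\[
|\om_0|\le B\ \text{ and }\ |\partial_\al^2h(0,\al)|\le\frac B{|I|\,d(\al)}\ \text{ in }I,\qquad B\,\Theta(t_1,\al_0)\le\e_0 .
\]
Then for $0<t\le t_1$ and $\al\in I$:
\begin{enumerate}
\item[(a)] $J(\al')\le C_0J(\al)$ whenever $|\al'-\al|\le d(\al)$. Also $|f(\al)|\le2\rho(\al)$, and $J(s,\al)\le2J(t,\al)$ for $s\le t$.
\item[(b)] $\rho(\al)\les\rho(\al_0)$ and $J(\al_0)\les(\rho(\al_0)/\rho(\al))^{C_0}J(\al)$.
\item[(c)] If $S\ge2$ and $t_1+\sup_{[0,t_1]}\|\om\|_{H^1}\le e^S$, then $J(\al_0)\les S^{2C_0}J(\al)$.
\end{enumerate}
\end{prop}

In particular, $J\les J(\al_0)$ on $I$ and $J\gtr J(\al_0)$ on the middle half of $I$.

\begin{proof}
We give the proof for smooth solutions, assuming at the endpoints only that $\dot y\le B$ on $[0,t_1]$, where $y=1/J$. The general case follows by shrinking $I$ slightly, doubling $B$, and mollifying $\om_0$.

Fix a large constant $\Lambda$, and then $\e_0$ small in terms of $\Lambda$. We work on the maximal time interval on which
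\begin{equation}\label{eq:boot}
J(\al')\le\Lambda J(\al)\quad\text{whenever }|\al'-\al|\le d(\al),
\end{equation}
and show that equality never occurs. On this time interval, $B\Theta\le\Lambda\e_0$ in $I$.

\emph{Step 1: a nearly monotone quantity.} Put $p=(\log J)_x$ and $P=Jp=(\log J)_\al$, so that $\dot p=f_x-pf$ and $\dot P=Jf_x$. Define
\[
\cP w=w_{xx}-pw_x+\tfrac16p^2w,\qquad \cN=-J\,\cP f .
\]
From \eqref{eq:jets} and $F_x=2\Re\langle\tilde V,\tilde V_x\rangle$ we get $\dot\cN=\cS-Jp^2\om^2+J\om\om_{xx}$, where
\begin{align*}
\cS&=J\Big(6\|\tilde V_x-\tfrac p6\tilde V\|^2+\tfrac12f_x^2-\tfrac13pff_x+\tfrac1{12}p^2f^2+\tfrac12\om_x^2-p\om\om_x+\tfrac{13}{12}p^2\om^2\Big)\\
&\gtr J(f_x^2+p^2f^2+\om_x^2+p^2\om^2).
\end{align*}
Let $e_0(\al)=2B/(|I|d(\al))$ and $\cE=e_0+\int_0^t\cS\,ds$. Note that $\int_Id(\al)e_0\,d\al=2B$. By Cauchy--Schwarz, $P^2\les\Theta\cE$, and so $\int_0^tJp^2\om^2\,ds\les(B\Theta)^2\cE$. By \eqref{eq:jets}, $|D_t(J\om_{xx})|\le|\om||\cN|+C\cS$. Since $\int_0^t|\om|\,ds\le B\Theta$ is small, these inequalities give
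\begin{equation}\label{eq:N}
\tfrac12\cE-2e_0\le\cN\le2\cE .
\end{equation}
The quantity $\kappa=y_{\al\al}/y=P^2-P_\al$ vanishes initially and satisfies $\dot\kappa=J\cN+\frac16P^2f$. We have $\int_0^tP^2|f|\,ds\les(\sup_{s\le t}|P|)(\Theta\cE)^{1/2}$. Hence
\begin{equation}\label{eq:P}
\sup_{s\le t}\,(P^2+|P_\al|)\les\Theta\cE .
\end{equation}

\emph{Step 2: a lower bound for $f$.} Differentiating $y_{\al\al}=\kappa y$ in time gives
\[
\dot y_{\al\al}=\cN+(\kappa-\tfrac16P^2)\dot y .
\]
If $\dot y\le6B$ on $I$, or if $t=0$, then \eqref{eq:N} and \eqref{eq:P} give $\dot y_{\al\al}\ge-2e_0$ on $\{\dot y>B\}$. Using the Green function of each component of this set, we find $\dot y\le5B$. By continuity this bound always holds. Therefore
\begin{equation}\label{eq:flow}
f\ge-5BJ\ge-5\Lambda\e_0\rho .
\end{equation}
This gives the last two assertions in (a).

\emph{Step 3: convexity.} By \eqref{eq:P}, we have $|\cP\rho|+\rho(p^2+|p_x|)\les\rho\Theta\cE/J^2=\cE/J$. Fix a small absolute $\lam\le2^{-10}$ and put $g=f+\lam\rho$. Then $\frac12\lam\rho\le g\le3\rho$, and by \eqref{eq:N}, for a small $c>0$,
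\[
g_{xx}\le pg_x-(\tfrac16+c)p^2g-cg(p^2+|p_x|)+2e_0/J .
\]
The first two terms on the right add up to at most $(1+\gamma)g_x^2/g$, with an absolute $\gamma\in(\frac14,\frac12)$. Thus $\phi=g^{-\gamma}$ satisfies
\begin{equation}\label{eq:phi}
\phi_{xx}\ge\big(c\gamma(p^2+|p_x|)-q\big)\phi,\qquad 0\le q\les e_0\Theta/J^2 .
\end{equation}
By \eqref{eq:boot}, $\operatorname{dist}(x,\partial X(I))\le\Lambda d(\al)J$. So $\int\operatorname{dist}(x,\partial X(I))\,q\,dx\le C\Lambda^2\e_0\le\frac12$.

We draw two conclusions on any subinterval of $X(I)$. Let $\bar\phi$ be the affine function that agrees with $\phi$ at its endpoints. Then
\begin{equation}\label{eq:two}
\phi\le2\bar\phi,\qquad \operatorname{osc}\log J\les1+\log(\max\phi/\min\phi).
\end{equation}
Indeed, the Green function $\mathsf g$ of the subinterval satisfies $\mathsf g(x,x')\bar\phi(x')\le\mathsf g(x',x')\bar\phi(x)$. Hence $\max(\phi/\bar\phi)\le1+\frac12\max(\phi/\bar\phi)$, which is the first bound. For the second, start from a minimum of $\phi$ and cut, in each direction, where $\phi$ first reaches $4^j\min\phi$. By the first bound, $\phi$ varies by a factor at most $8$ on each piece. Integrating \eqref{eq:phi} against the weight $\mathsf g(x,x)$ of the piece gives $\int\mathsf g(x,x)(p^2+|p_x|)\,dx\les1$. This implies $\int|p|\,dx\les1$ on the piece.

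\emph{Step 4: comparison of $\rho$.} Fix an interior label $\al_*$, and let $I'$ be the interval with center $\al_*$ and radius $d(\al_*)$. Put
\[
R=\max_{I'}\rho/\rho_*,\qquad v=f_*/\rho_*\in[-1,2].
\]
Here a star denotes the value at $\al_*$. We have $R\to1$ as $t\to0$. At a suitable maximum point $\al_1$, the upper right derivative satisfies
\begin{equation}\label{eq:R}
\frac{d}{dt}(\log R+v)\le f_1-\rho_1+\rho_*-F_*/\rho_* .
\end{equation}
We claim that this is negative if $R\ge(\log\Lambda)^C$. This is clear if $f_1\le\rho_1/2$. So let $f_1>\rho_1/2$, and assume by symmetry that $D=x_1-x_*>0$.

By \eqref{eq:two}, $\phi\le4(\rho_1/2)^{-\gamma}$ on an interval $[x_1-2cDR^{-\gamma},x_1]$. There $f\ge2^{-9}\rho_1-\lam\rho_1\gtr\rho_1$. Everywhere in $I'$ we have $f\ge-5B\Lambda J_*\ge-\rho_*$. So the average of $f$ over $[x_*,x]$ is $\gtr R^{1-\gamma}\rho_*$ for $x\in[x_1-cDR^{-\gamma},x_1]$.

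To the left of $\al_*$ in $I'$, \eqref{eq:two} gives $\phi\ge\phi_*/2$, and hence $f\les\rho_*$. By \eqref{eq:boot}, the image of this part has length at least $D/(2\Lambda^2)$. Lemma \ref{lem:F} now yields
\[
R^{1-\gamma}\rho_*\les F_*^{1/2}\log(R\Lambda).
\]
Since $f_1-\rho_1\le R\rho_*$ and $2-2\gamma>1$, the claim follows. Thus $R\les(\log\Lambda)^C$ at all times.

\emph{Step 5: conclusion.} Suppose that $J(\al')=\Lambda J_*$ for some $\al'\in I'$. Since $\Theta(\al')\le\Lambda\Theta_*$, we have $\rho(\al')\ge\rho_*$. Applying \eqref{eq:two} between $\al_*$ and $\al'$ gives $\log\Lambda\les1+\log R\les\log\log\Lambda$. This is false for large $\Lambda$, which proves (a). From now on $\Lambda$ is fixed. Step 4 with $\al_*=\al_0$, followed by \eqref{eq:two}, proves (b).

For (c), use \eqref{eq:R} with any $\al_*\in I$ and with $I'=I$. Suppose $f_1>\rho_1/2$. By Step 4, $\rho\asymp\rho_1$ on the middle half of $I$, whose image has length $\asymp|X(I)|$. So \eqref{eq:two} gives $f\gtr\rho_1$ on an interval of length $\asymp|X(I)|$. On a fixed fraction of that interval, $|u(x)-u(x_*)|\gtr\rho_1|x-x_*|$. On the other hand $D_t(1/\rho_*)=1-v\le2$, so $\rho_*\ge e^{-S}/2$. By H\"older continuity, $|f|\les\rho_*$ within distance $e^{-4S}$ of $x_*$. Lemma \ref{lem:F} gives $\rho_1\les\rho_*+SF_*^{1/2}$. Hence \eqref{eq:R} is negative for $R\ge CS^2$, so $R\les S^2$. Now (c) follows from (b).
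\end{proof}

\section{Global regularity and decay estimates}\label{sec:global}

We will need data that vanish on intervals. Call $\om_0$ \emph{admissible} with constant $\Gamma$ if there is a nonempty set $\cZ$ of at most $\Gamma$ points such that the following hold, with $d_\cZ=\operatorname{dist}(\cdot,\cZ)$:
\begin{itemize}
\item $\om_0$ is $\Gamma$-Lipschitz and smooth off $\cZ$, and $|\partial_\al^2h(0,\al)|\le\Gamma/d_\cZ$;
\item on each component of $S^1\setminus\cZ$, either $\om_0\equiv0$ or $d_\cZ/\Gamma\le|\om_0|\le\Gamma d_\cZ$.
\end{itemize}
Nondegenerate data are admissible. After the next lemma, constants in this section depend only on $\Gamma$.

\begin{lem}\label{lem:global}
Smooth data and admissible data give global solutions.
\end{lem}

\begin{proof}
Suppose that the lifespan $T$ is finite. It suffices to bound $\om$ on $[0,T)$ near each label $a$. Lemma \ref{lem:particle} does this unless $\om_0(a)=0$ and $a$ is active on $[0,T)$. In that case consider a side of $a$ on which $\om_0$ does not vanish identically. Let $b$ be a nearby label on this side, $I$ the interval between $a$ and $b$, and $B=C|I|$.

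As long as $b$ is active and $B\Theta(t,\al_0)\le\e_0$, Proposition \ref{prop:harnack} gives $|I|\max_IJ\les|X(I)|\le2\pi$. Hence
\[
B\Theta(t,\al_0)\le B\Theta(T-\delta,\al_0)+C\delta .
\]
This is less than $\e_0$ if first $\delta$ and then $|I|$ is small. So $|\om(t,b)|\le BJ(t,b)\le C$ while $b$ is active. Afterwards $|\om(t,b)|$ decreases.
\end{proof}

\subsection{Regular labels}
Let $\om_0$ be admissible. Cut each component of $\{\om_0\ne0\}$ at its midpoint, and call the halves \emph{flanks}. We parametrize a flank by the distance $b\in(0,b_0]$ from $\cZ$, so that $|\om_0(b)|\asymp b$. We fix a large constant $C_1$, then a small $\e_1$, and then a much smaller $\e_2$. Put
\[
D_b(t)=bJ(t,b/2).
\]
Let $s_b$ be the last time at which $b$ is active and $\int_0^tD_b\,ds\le\e_2$, and let $s_b=0$ if $b$ is never active. It is finite by Lemma \ref{lem:particle}(b). Call $b$ \emph{regular} if $s_b=0$ or if some $a\in[0,b/C_1]$ is active at time $s_b$.

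Suppose that $a\le b/C_1$ is active at a time $t\le s_b$. Then Proposition \ref{prop:harnack} applies to $[a,b]$ up to time $t$, with $B=\Gamma b$. Indeed, $b/2$ lies in the middle half of $[a,b]$, so the smallness condition at the center follows by continuity. Therefore
\begin{equation}\label{eq:hull}
bJ\les D_b\ \text{ on }[a,b],\qquad bJ\asymp D_b\ \text{ on }[b/3,3b/4],\qquad D_b\les1 .
\end{equation}

\begin{lem}\label{lem:regular}
Let $b$ be regular.
\begin{enumerate}
\item[(a)] $D_b(t)\les(1+t)^{-1}+E(t/2)^{1/3}$ for $t\le s_b$.
\item[(b)] $|\om(t,b)|\les D_b(t)$ for $t\le s_b$, and $|\om(t,b)|\les\min(D_b(s_b),(t-s_b)^{-1})$ for $t>s_b$.
\item[(c)] Suppose that $w(t)\geq0$, and that for all regular $b$ in the flank and all $t\le\min(s_b,T)$ the average of $f$ over $X(t,[b/3,b/2])$ is at most $w(t)\log(e+1/D_b)$. Then
\[
\int_{b\ \mathrm{regular}}\Theta(T,b)\,db\les L(T)\Big(1+\int_0^Tw\,dt\Big).
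\]
\end{enumerate}
\end{lem}

\begin{proof}
(a) Let $\Delta\asymp D_b$ be the distance between the averages of $X$ over $[b/3,2b/5]$ and $[b/2,3b/4]$. By \eqref{eq:hull}, $|\dot\Delta|\les\|u\|_{BMO}\les N$. Since $\int_0^t\Delta\,ds\les1$, either $\Delta(t)\les1/t$, or there is $t'\in[t/2,t]$ with $t-t'\les1/\Delta(t)$ and $\Delta(t')\le\Delta(t)/2$. In the second case $\Delta(t)^2\les(t-t')E(t/2)$. This proves (a).

(b) The first bound is in \eqref{eq:hull}. If $f(s_b,b)\le0$, the second follows from Lemma \ref{lem:particle}(c). Otherwise $\rho(s_b,b/2)=\lam/\e_2$, where $\lam=D_b(s_b)$. By Proposition \ref{prop:harnack}(a), $|D_t(1/\rho)|\le3$. So on $[t',s_b]$, with $t'=s_b-\e_2/(8\lam)>0$, we have $D_b\asymp\lam$ and $\rho(b/2)\asymp\lam/\e_2$ with absolute constants.

We claim that $F(b)\gtr\lam^2$ during this period. We have $|\om|\ge c\lam$ on $[b/3,3b/4]$ and $|\om|\le C\lam/C_1\le c\lam/2$ on $[b/C_1,2b/C_1]$. Both images have length $\asymp\lam$, by repeated use of Proposition \ref{prop:harnack}(a). Let $\Psi(x)$ be the average of $\om$ between $x$ and $x_b=X(b)$, and let $\bar\Psi$ be the mean of $\Psi$ on $X([a,b])$. Take a bump $\eta$ of integral one in either image, with $|\eta'|\les\lam^{-2}$. By Lemma \ref{lem:F},
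\[
\Big|\int\eta\om-\bar\Psi\Big|=\Big|\int\eta'(x)(x-x_b)(\Psi-\bar\Psi)\,dx\Big|\les F(b)^{1/2}.
\]
Comparing the two bumps proves the claim.

Thus $\dot f\le\frac12f^2-c\lam^2$ at $b$. As $b$ is active at $s_b$, this forces $f(t',b)\gtr\lam$. So $\rho(t',b)\gtr\lam$, and Proposition \ref{prop:harnack}(b) gives $|\om(s_b,b)|\ge|\om(t',b)|\gtr\lam$ and $f(s_b,b)\les\lam$. Lemma \ref{lem:particle}(c) completes the proof of (b).

(c) Let $W=1+\int_0^Tw\,dt$ and $\lam_b=\sup_{t\le T}|\om(t,b)|$. For $D\le\frac12$, let $n(D)$ count the dyadic intervals $[2^{-k-1},2^{-k}]$ that contain a regular $b$ with $\lam_b\ge D$. We claim that $n(D)\les W\log(1/D)$.

We may discard the $O(\log(1/D))$ intervals where $b\gtr D$. For each remaining $b$, part (b) shows that $|X([b/3,b/2])|$ crosses from $cD/2$ to $cD$ during a time interval $\mathcal T_b\subset[0,\min(s_b,T)]$, and stays between these values there. Hence $\int_{\mathcal T_b}w\,dt\gtr1/\log(1/D)$. If $b'<b$ are regular and $t\le\min(s_b,s_{b'})$, then \eqref{eq:hull} with $a\le b'/C_1$ gives $D_{b'}\les(b'/b)D_b$. So $\mathcal T_b$ and $\mathcal T_{b'}$ are disjoint once $b/b'$ exceeds a constant. The claim follows.

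By Lemma \ref{lem:particle}(b), $\Theta(T,b)\les\min(1,T\lam_b)/b$. The integral in (c) is therefore $\les\sum_{j\ge1}2^{-j}n(2^{-j}/(1+T))\les L(T)W$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:global}]
Global existence is Lemma \ref{lem:global}. Let $\om_0$ be nondegenerate. If a zero survives, all labels in its two flanks are regular, so $\om$ is bounded there by Lemma \ref{lem:regular}(b) and \eqref{eq:hull}. Every other zero has a neighborhood that is inactive after a finite time. Away from the zeros we use Lemma \ref{lem:particle}(c) with $s=0$.
\end{proof}

\subsection{The remaining labels}
Consider a flank that has irregular labels, and let $b^*$ be their supremum. Put $M_*(t)=\sup_{b\le b^*}|\om(t,b)|$, and let $\tau\le\infty$ be the time at which $\int_0^tM_*\,ds$ reaches $\e_1$.

First let $\al<b^*/C_1$, and take an irregular $b\ge C_1\al$. Then $\al$ can be active only before $s_b$. While it is active, \eqref{eq:hull} and Proposition \ref{prop:harnack}(a) give $\sup_{(0,b]}|\om|\les D_b$; recall that $|\om|$ decreases at inactive labels. We let $b\to b^*$ and use $\e_2\ll\e_1$. This shows that
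\begin{equation}\label{eq:deep}
\al\text{ is inactive from time $\tau$ on},\qquad \sup_t|\om(t,\al)|\les\al/b^* .
\end{equation}

Next let $b\in[b^*/C_1,b^*]$ be active at a time $t\le\tau$. If $\al\le b^*$ is active at a time $s\le t$, Proposition \ref{prop:harnack} applies between $\al$ and $b$ up to time $s$, because $\e_1$ is small. Its part (c) and Lemma \ref{lem:stab} give $J(s,\al)\les Q(t)^CJ(t,b)$. Hence
\begin{equation}\label{eq:dom}
M_*(t)\les Q(t)^C|\om(t,b)| .
\end{equation}
Suppose $\tau<\infty$. If $b$ is active at $\tau$, integrating \eqref{eq:dom} gives $|\om_0(b)|\Theta(\tau,b)\gtr Q(\tau)^{-C}$. Then $f\le2\rho\les Q(\tau)^C|\om|$ at $(\tau,b)$. By Lemma \ref{lem:particle}(c),
\begin{equation}\label{eq:after}
M_*(t)\les Q(\tau)^C\min\big(M(\tau),(t-\tau)^{-1}\big)\qquad(t>\tau).
\end{equation}
Let $\tau_j$ denote the times $\tau$ of the at most $2\Gamma$ flanks, and let $M_{\rm reg}$ be the supremum of $|\om|$ over regular labels. Since $\log M\les Q$, we obtain
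\begin{equation}\label{eq:K}
K(t)\les1+\int_0^tM_{\rm reg}\,ds+L(t)\sum_{\tau_j<t}Q(\tau_j)^C .
\end{equation}

\begin{lem}\label{lem:poly}
For admissible data, $M(t)\les(2+t)^C$ and $\|u(t)\|_{L^\infty}\les LN+(1+t)^{-2}$.
\end{lem}

\begin{proof}
We have $M_{\rm reg}\les1$. Induction over the times $\tau_j$ in \eqref{eq:K} gives $Q(t)\les(2+t)^C$. Fix $t$ and put $\Lambda=C'Q(t)^{C'}$ with $C'$ large. Suppose that $M$ first reaches $\Lambda^i$, with $i\ge1$, at a time $t_i\le t$. This happens at an active label in $[b^*/C_1,b^*]$ of some flank.

If $t_i\le\tau$, then \eqref{eq:dom} and Lemma \ref{lem:stab} give $f\les Q^C|\om|$ at time $t_i$ for all labels in this range. By Lemma \ref{lem:particle}(c) and \eqref{eq:deep}, $M_*<\Lambda^{i+1}$ from then on. If $t_i>\tau$, the same follows from \eqref{eq:after}. So different $i$ belong to different flanks, and $M(t)\le\Lambda^{2\Gamma+1}$.

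The bound for $u$ follows by splitting its Fourier series at a large power of $2+t$.
\end{proof}

\subsection{A decay estimate}
Let $\ell(t)$ be the measure of $\{x:\om(t,x)\ne0\}$.

\begin{prop}\label{prop:decay}
Let $\om_0$ be admissible. Suppose that $E(0)\le\Gamma$ and
\begin{equation}\label{eq:hyp}
E(t)\le\Gamma\big(N(t)\ell(t)+(1+t)^{-3}\big)\qquad(0\le t\le T).
\end{equation}
Then for $t\le T$,
\[
(1+t)^3E(t)+K(t)+\int_0^t\ell\,ds\les L(t)^C .
\]
\end{prop}

\begin{proof}
Let $Y=1+\sup_{s\le t}(1+s)^3E(s)$, and let $\Sigma$ be the sum in \eqref{eq:K}. Lemma \ref{lem:regular}(a),(b) gives $M_{\rm reg}(s)\les Y^{1/3}/(1+s)$ for $s\le t$. Thus
\[
K\les L(Y^{1/3}+\Sigma).
\]
The hypothesis of Lemma \ref{lem:regular}(c) holds with $w=CM$, since $\|f\|_{BMO}\les M$. By \eqref{eq:deep} and Lemma \ref{lem:particle}(b), $\int_0^{b^*}\Theta\,db\les L$. Therefore $\int_0^t\ell\,ds\les LK$.

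For $2\le s\le t$, choose $s'\in[s/2,s]$ with $N(s')^2\les E(s/2)/s$ and $\ell(s')\les LK/s$. By \eqref{eq:hyp},
\[
E(s)\le E(s')\les(Y^{1/2}LK+1)s^{-3}.
\]
Hence $Y\les L^2K^2$. It follows that $K\les L^{5/3}K^{2/3}+L\Sigma$, so $K\les L^5+L\Sigma$. Induction over the times $\tau_j$ gives $K\les L^C$, and the other two bounds follow.
\end{proof}

\section{The one-point relaxation criterion}\label{sec:criterion}

Let $\om_0$ be nondegenerate. For large $t$, we have $f>0$ at the survivors and $f<0$ at all other zeros. So $h$ does not vanish on the circle, and it crosses the positive axis exactly at the survivors, where $(\arg h)_x=-\om_0'/f$. Since $h$ vanishes at the center of the disc, the argument principle gives
\begin{equation}\label{eq:wind}
\sum_{\al\ \mathrm{survivor}}\operatorname{sgn}(-\om_0'(\al))=\#\{\text{zeros of $h$ in the disc}\}\ge1 .
\end{equation}

Now assume that there is one survivor. Then $m>0$, and $h=zg$ with $z=e^{ix}$ and $g$ holomorphic without zeros. We use the frame in which the survivor stays at $x=0$. The angle $\theta=\arg h$ lies in $(0,2\pi)$ for $x\in(0,2\pi)$. Outside integrals, $F,G,\sigma,V,V_x$ and derivatives of $f$ are evaluated at $x=0$. A superscript $\circ$ denotes the value at the center of the disc. Put
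\[
A=f(0)>0,\qquad \beta=\theta_x(0)=m/A,\qquad Z=f_{xx}-f_x^2/A .
\]

\subsection{A finite-part inequality}
Let $\zeta=\frac12(1+\beta+(1-\beta)z)$ and $\vartheta=x-2\arg\zeta$. Then
\[
\cot\frac\vartheta2=\frac1\beta\cot\frac x2,\qquad 1-\cos\vartheta=\frac{\beta^2(1-\cos x)}{|\zeta|^2},\qquad \theta-\vartheta=O(x^2).
\]
Define the functions
\[
\Phi=\log\frac{g\zeta^2}A,\qquad k=\zeta\exp\Big(\frac{\Phi}{2\beta}\,\frac{1+z}{1-z}\Big).
\]
They are holomorphic and smooth up to the circle, because $\Phi(0)=0$. Note that $\Im\Phi=\theta-\vartheta$, that $(1+z)/(1-z)=i\cot\frac x2$, and that $k(0)=e^{if_x/m}$.

For a holomorphic function $q$ with values in a Hilbert space, smooth up to the circle, let
\[
\mathcal I(q)=\frac{m^3}{2\pi}\ \mathrm{f.p.}\!\int\frac{\|q\|^2}{1-\cos\theta}\,dx .
\]
The finite part is the constant term, as $\e\to0$, of the integral over $\e<x<2\pi-\e$.

\begin{lem}\label{lem:fp}
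Let $U=Z+m+\frac{m^2}{2A}-\frac A2$. Then
\[
\mathcal I(q)\ge-A^2\big(2m\Im\langle q,q_x\rangle+U\|q\|^2\big)\big|_{x=0}.
\]
For $q=1$, the difference $\Delta$ of the two sides satisfies $\Delta\gtr m^3\|\theta-\vartheta\|_{L^2}^2+mA^2|k(0)-k^\circ|^2$.
\end{lem}

\begin{proof}
On $(0,2\pi)$, the function $-\log(1-\cos\theta)$ has derivative $-\cot\frac\theta2$ and second derivative at least $\frac12$. Comparing it with its tangent at $\vartheta$ gives
\[
\frac1{1-\cos\theta}-\frac{|k|^2}{\beta^2(1-\cos x)}\ge c(\theta-\vartheta)^2 .
\]
The left side is bounded, since $\theta-\vartheta=O(x^2)$. So the inequality can be integrated in the finite-part sense. Next, $\mathrm{f.p.}\int e^{inx}(1-\cos x)^{-1}dx=-2\pi|n|$. For $w=kq$ this gives
\[
\mathrm{f.p.}\!\int\frac{\|w\|^2dx}{1-\cos x}=\int\frac{\|w-w(0)\|^2dx}{1-\cos x}-4\pi\Im\langle w,w_x\rangle(0).
\]
The integral on the right is $\gtr\|w^\circ-w(0)\|^2$. Finally, at $x=0$ we have $(\log|h|)_{xx}=Z/A+\beta^2$, and hence
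\[
\Im(\log k)_x=\frac{1-\beta}2+\frac{\Re\Phi_{xx}}{2\beta}=\frac{1-\beta}2+\frac1{2\beta}\Big(\frac ZA+\frac{3\beta^2-1}2\Big)=\frac U{2m}.\qedhere
\]
\end{proof}

\subsection{The Lyapunov functional}
Let $\mathcal R=\mathcal I(g^{-1/2})$. Its integrand is $(|h|-f)^{-1}=-\om^{-1}\cot\frac\theta2$. Since $\dot\theta=-\om(\frac12+F/|h|^2)$, we have
\[
(D_t+f)\frac1{|h|-f}=-\frac{\frac12+F/|h|^2}{1-\cos\theta}\qquad(x\ne0).
\]
The flux through $x=\pm\e$ has the form $c(t)/\e+O(\e)$, so it has no finite part. Hence $\dot{\mathcal R}=-\frac12\mathcal I(1)-\mathcal I(V/g)$. By \eqref{eq:gram},
\[
j:=\Im\langle V,V_x\rangle=2\sigma-\tfrac12(F-\tfrac12A^2).
\]
For $q=V/g$ we have $A^2\Im\langle q,q_x\rangle=j+(1-\beta)F$. Lemma \ref{lem:fp} gives
\[
\dot{\mathcal R}\le(\tfrac12A^2+F)U+\tfrac12mA^2+4m\sigma+mF-2m^2F/A-\tfrac12\Delta .
\]
By \eqref{eq:jets} and \eqref{eq:gram}, $\dot A=\frac12A^2-F$ and
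\[
\frac d{dt}(AZ)=-(\tfrac12A^2+F)Z-\tfrac12m^2A-A^3+AF-AG_1,\qquad G_1=G-\frac{2f_x}AF_x+\frac{f_x^2}{A^2}F .
\]
The terms containing $Z$ cancel in the sum, and we find
\begin{equation}\label{eq:sum}
\frac d{dt}(\mathcal R+AZ)\le-A(A-m)^2-\Big(2m-\frac{3m^2}{2A}+\frac A2\Big)\dot A+4m\sigma-AG_1-\tfrac12\Delta .
\end{equation}

We next absorb $4m\sigma$. Since $\frac14F_x^2+j^2\le F\|V_x\|^2$,
\[
G_1\ge G-F_x^2/F\ge\tfrac13G+8\sigma+4j^2/F .
\]
Let $n=(m-2A)_+$. We have $4n\sigma=2nj-n\dot A$ and $2nj-4Aj^2/F\le n^2F/(4A)$. Therefore
\[
4m\sigma-AG_1\le-\tfrac13AG-\Big(n+\frac{n^2}{4A}\Big)\dot A+\tfrac18n^2A .
\]
Choose a function $\chi(A)$ with $\chi'=2m-\frac{3m^2}{2A}+\frac A2+n+\frac{n^2}{4A}$, and put $\cL=\mathcal R+AZ+\chi(A)$. As $n\le|A-m|$, \eqref{eq:sum} becomes
\begin{equation}\label{eq:lyap}
\dot\cL\le-\tfrac78A(A-m)^2-\tfrac13AG-\tfrac12\Delta .
\end{equation}
Lemma \ref{lem:fp} with $q=g^{-1/2}$ gives the lower bound
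\[
\cL\ge\chi(A)-2mA+\tfrac12(A^2+m^2).
\]
The derivative of the right side in $A$ is asymptotic to $-5m^2/(4A)$ as $A\to0$, and to $3A/2$ as $A\to\infty$. So the right side tends to $+\infty$ at both ends.

\subsection{Proof of Theorem \ref{thm:criterion}}
Constants now depend on the solution. By \eqref{eq:lyap} and the lower bound, $A$ stays in a compact subset of $(0,\infty)$, and
\[
\cD=(A-m)^2+G+\|\theta-\vartheta\|^2_{L^2}+|k(0)-k^\circ|^2
\]
is integrable in time. We have $|\vartheta-x|\les|A-m|$ and $g^\circ=A-4iS_1+2iS_2$. Since $\Im\log g=\theta-x$, it follows that $\|\log(g/m)\|_{L^2}^2\les\cD$ whenever $\cD$ is small. As $\om$ is bounded, $|\om+m\sin x|\les\min(1,|\log(g/m)|)$. Hence
\[
\|\om+m\sin x\|_{L^2}^2\les\cD .
\]
By \eqref{eq:DG} and Theorem \ref{thm:global}, the left side has a bounded time derivative. So it tends to zero, and interpolation gives convergence in $L^p$.

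It remains to show that the position $x_0(t)$ of the survivor converges. We have $\dot x_0=2\Re T_1=-2\Re S_1$ and $D_tf_x=-F_x=2A\Re S_1+O(G)$. So the derivative of $mx_0+f_x$ is $O(\cD)$, and this sum converges. When $\cD$ is small, $|k^\circ-1|^2\les\cD$. Thus $|e^{if_x/m}-1|^2\les\cD$. Since $D_tf_x\in L^1+L^2$, the function $f_x$ is uniformly continuous in time. It therefore converges to a point of $2\pi m\mathbb Z$, and $x_0$ converges too. \qed

\section{Density of relaxing data}\label{sec:dense}

The condition that $H\om<0$ at all but one zero, at a given time, is stable under $C^1$-small changes of a nondegenerate datum. So $\cG$ is open.

For density, fix an open ball of $\|\cdot\|_*$ in the smooth functions with mean zero. It contains nondegenerate data by Sard's theorem. Among them choose $\bar\om$ with the fewest survivors $a_1,\dots,a_n$. We assume $n\ge2$ and derive a contradiction. By \eqref{eq:wind} we may take $\bar\om'(a_1)<0$, and we translate so that $a_1=0$.

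\subsection{Three perturbations}
Choose disjoint small closed intervals $W_j$ centered at $a_j$ on which $\bar\om'\ne0$. At some finite time, all labels outside their interiors are inactive. The same is true for data close to $\bar\om$ in $H^1$. By the minimality of $n$, there is $\delta_0>0$ with the following property.

\smallskip
\noindent(P) \emph{If $\om_0$ is nondegenerate, $\|\om_0-\bar\om\|_*<\delta_0$, and $\om_0$ has exactly one zero in each $W_j$, then all these zeros survive.}
\smallskip

Fix a smooth bump $\chi$ of integral one, supported away from the $W_j$ and from the zeros of $\bar\om$. We restore mean zero, without further mention, by subtracting a small multiple of $\chi$.

Let $\eta_0,\eta_1\ge0$ vanish on $[0,1]$ and equal one on $[2,\infty)$. Take $\eta_1$ smooth. Take $\eta_0$ smooth on $[1,\infty)$ and positive on $(1,\infty)$, with $\eta_0'(1+)>0$. For $j=1,2$, multiply $\bar\om$ in $W_j$ by
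\[
\frac1k\Big[\eta_0\Big(\frac{|\al-a_j|}d\Big)+\sum_{i=1}^{k-1}\eta_1\Big(\frac{|\al-a_j|}{2^id}\Big)\Big],
\]
where $2^kd$ is small. Call the result $\om_0^0$. It is admissible and vanishes on $I_j=[a_j-d,a_j+d]$ for $j=1,2$.

For $w=\bar\om\cdot(1-\eta_1(|\cdot-a_j|/\lam))$ we have $\|w'(\cdot+y)-w'\|_{L^2}\les\min(\lam^{1/2},|y|\lam^{-1/2})$. The sum of these bounds over dyadic $\lam$ is $\les|y|^{1/2}$. The term with $\eta_0$ is also $\les|y|^{1/2}$. So we can fix $k$ large and $d$ small such that $\|\om_0^0-\bar\om\|_*<\delta_0/3$.

For a large parameter $T$, put
\[
r=T^{-4},\qquad s=\exp(-T^{1/4}),\qquad T_*=T^{5/2},
\]
and define
\[
\om_0^1=\om_0^0-\delta\al\Big(1+\frac\al r\Big)\mathbf 1_{[-r,0]},\qquad
\om_0^2=\om_0^1-\delta\al\Big(1-\frac\al s\Big)\mathbf 1_{[0,s]} .
\]
Each bump has $\|\cdot\|_*$ norm $\les\delta$. We fix $\delta>0$ so that all three data are within $\delta_0/2$ of $\bar\om$. They are admissible with a constant independent of $T$, so the solutions $\om^0,\om^1,\om^2$ are global. From now on, constants are independent of $T$.

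\begin{lem}\label{lem:survive}
All labels in $I_2$ survive for all three solutions. In addition, the following labels survive: all of $I_1$ for $\om^0$, all of $[0,d]$ for $\om^1$, and $0$ for $\om^2$. If $I_2'$ is the middle third of $I_2$, each solution satisfies
\begin{equation}\label{eq:budget}
E(t)\les\max_{\al\in I_2'}f(t,\al)\qquad(t\ge0).
\end{equation}
\end{lem}

\begin{proof}
For $j=1,2$, take a point $p_j$ in the interior of the listed interval in $W_j$; for $\om^2$ take $p_1=0$. The datum has one sign, in the weak sense, on each side of $p_j$ in $W_j$. Its mollifications have the same property with points $p_j^\e\to p_j$. For $\om_0^2$ we use here that it is $C^1$ near $0$ with slope $-\delta$.

Add $\e\bar\om'(a_j)(\al-p_j^\e)$, cut off outside $W_j$. The resulting data satisfy the hypotheses of (P), so the $p_j^\e$ survive. These data converge in $H^1$, so the $p_j$ survive in the limit. The endpoints follow by continuity.

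On $I_2$ the function $J$ increases in time and has integral at most $2\pi$. So there is a label in $I_2'$ with $1\le J\le C$ for all time. At this label $\dot y\le0$ forever, and \eqref{eq:convex} gives
\[
f(t)\ge-\dot y(t)\ge\int_t^\infty Fy\,dt'\gtr E(t).\qedhere
\]
\end{proof}

\subsection{Decay of the solution with one bump}

\begin{lem}\label{lem:one}
For large $T$, the solution $\om^1$ satisfies the conclusion of Proposition \ref{prop:decay} on $[0,T]$. On this time interval,
\begin{equation}\label{eq:far}
|X([-d,-r])|\ge d/2,\qquad |X([-r,0])|\le\tfrac14,\qquad \max_{I_2'}f\les N\ell+T^{-3}.
\end{equation}
\end{lem}

\begin{proof}
Let $\mu$ be the integral of $\om^1$ over $X([-r,0])$. We argue by continuity, assuming that
\[
|X([-d,-r])|\ge d/4,\qquad \mu\le T^{-3}.
\]
The complement of $X(I_1\cup I_2)$ consists of two arcs, each of length at most $\ell$. Since $J\ge1$ on $I_2$ and $[0,d]$, these arcs and the bump are at mutual distances $\gtr1$. Let $\mu_j$ be the integral of $\om^1$ over the $j$-th arc and $x_j$ a point in it. Then $\mu_1+\mu_2=-\mu$.

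Let $x$ lie in $X(I_2')$ or in $X([d/3,2d/3])$. It is at distance $\gtr1$ from the support of $\om^1$. On the $j$-th arc, replace the kernel of $H$ by its value at $x_j$. The error is the integral of $\om^1$ against a function with bounded Lipschitz constant and support of length $\les\ell$. Such a function has $\dot H^{1/2}$ norm $\les\ell$. Thus
\[
f(x)=\frac{\mu_1}{2\pi}\Big(\cot\frac{x-x_1}2-\cot\frac{x-x_2}2\Big)+O(N\ell+T^{-3}).
\]
The bracket has size $\asymp1$ and has opposite signs on the two sets. But $f\ge0$ on both, by Lemma \ref{lem:survive}. Hence $|\mu_1|\les N\ell+T^{-3}$, which gives the last bound in \eqref{eq:far}.

By \eqref{eq:budget}, Proposition \ref{prop:decay} applies up to the current time $t$. With Lemma \ref{lem:poly}, it gives
\begin{equation}\label{eq:int}
\int_0^tN\,dt'\les1,\qquad \int_{T_0}^t\|u\|_{L^\infty}\,dt'\les T_0^{-1/2}\quad(1\le T_0\le t).
\end{equation}
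In $\dot\mu=2\int_{X([-r,0])}\om f\,dx$, the self-interaction of the bump cancels, and the remaining strain is $O(N)$. So $\mu\les r^2\ll T^{-3}$.

Finally, fix $T_0$ large. On $[0,T_0]$ the flow of $\om^1$ tends to that of $\om^0$ as $T\to\infty$, and $J\ge1$ on $I_1$ for $\om^0$. After $T_0$, lengths change by $O(T_0^{-1/2})$. This gives the first two bounds in \eqref{eq:far} and closes the argument.
\end{proof}

\subsection{The solution with two bumps is frozen}
From now on $L=L(T)$. As long as $t\le T$ and $\|\om^2-\om^1\|_{L^\infty}\le1/T$, both solutions have $K\les L^C$. Lemma \ref{lem:stab} then bounds their $H^1$ norms by $\exp(L^C)$, and gives $\|u^2-u^1\|_{L^2}\le s\exp(L^C)$. By interpolation and Gronwall's inequality,
\[
\|h^2-h^1\|_{L^\infty}+\|X^2-X^1\|_{L^\infty}\le s^{1/4}\exp(L^C).
\]
This is much smaller than $1/T$, so it holds on all of $[0,T]$.

By Lemma \ref{lem:one}, there is a time in $[T/2,T]$ at which $\om^1$ has $N\ell\les L^CT^{-3}$. At that time $\max_{I_2'}f\les L^CT^{-3}$ for $\om^1$, and hence for $\om^2$. \emph{All quantities below refer to $\om^2$.} By \eqref{eq:budget},
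\[
E(T)\les L^CT^{-3},\qquad\text{so}\qquad \int_T^{T_*}N\,dt\les L^CT^{-1/4}.
\]
By Lemma \ref{lem:poly}, all particles move by $o(1)$ during $[T,T_*]$. With \eqref{eq:far} and \eqref{eq:int}, we conclude that for $t\le T_*$ the interval $X([-r,s])$ has length at most one, and its distance from the rest of the support is at least $d/4$. So the rest of the vorticity contributes $O(N)$ to $f$ on this interval. Also $\int_0^{T_*}N\,dt\les1$.

\subsection{Growth of the two bumps}
Let $\mu_+,\mu_-$ be the integrals of $|\om|$ over the images of the inner flanks $[-r/2,0]$ and $[0,s/2]$. Let $d_+,d_-$ be the lengths of these images. Let $\nu_+,\nu_-$ be the corresponding integrals for the outer flanks $[-r,-r/2]$ and $[s/2,s]$. Put $\mu=\mu_++\mu_-$.

The time derivative of each of these integrals is $2\int|\om|f\,dx$ over the same set, and self-interactions cancel. The kernel $\cot\frac x2$ is odd, and it is positive and decreasing on $(0,1]$. So each bump produces a positive strain on the other bump, and this strain is larger on the inner flank than on the outer one. Within one bump, the outer flank produces a positive strain on the inner flank, and the inner flank a negative strain on the outer one. Consequently, on $[0,T_*]$,
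\begin{equation}\label{eq:mass}
\frac d{dt}\log\mu_\pm\ge\frac{c\mu_\mp}{d_++d_-}-CN,\qquad \frac d{dt}\log\frac{\nu_\pm}{\mu_\pm}\le CN .
\end{equation}
In particular $\nu_\pm\les\mu_\pm$, $\mu\gtr r^2$, and $\mu_\pm(t')\les\mu_\pm(t)$ for $t'\le t$.

The label $0$ survives, so every label $b$ in an inner flank is regular, and we can take $a=0$ in \eqref{eq:hull}. This gives $D_b^2\les\mu_\pm$ for $t\le s_b$. By Lemma \ref{lem:regular}(b), $|\om|\les\sqrt{\mu_\pm}$ on the inner flanks. Hence $d_\pm\gtr\sqrt{\mu_\pm}$.

We now estimate the average of $f$ over $X([b/3,b/2])$ for $t\le s_b$. The inner flanks contribute $\les\sqrt\mu\,\log(e+1/D_b)$. By \eqref{eq:hull}, $|X([0,b/2])|\les|X([b/2,3b/4])|$. So the two outer flanks are at distances $\gtr d_+$ and $\gtr d_-$, and they contribute $\les\nu_+/d_++\nu_-/d_-\les\sqrt\mu$. Thus Lemma \ref{lem:regular}(c) applies with $w=C(\sqrt\mu+N)$, and gives
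\[
\int_0^{T_*}(d_++d_-)\,dt\les L\,\Xi,\qquad \Xi:=\int_0^{T_*}\sqrt\mu\,dt\gtr rT_* .
\]
The same holds for any choice of the scale $r$ for which Lemma \ref{lem:one} is valid and $rT_*\ge1$. The proof of that lemma, and of everything after it, used only that $r\to0$, that $r$ is a power of $T$, and that the initial mass $\asymp r^2$ of the bump is $o(T^{-3})$. The value $T^{-4}$ is an admissible value for this mass. We therefore make our final choice
\[
r=T^{-2},\qquad\text{so that}\qquad r^2=T^{-4}\quad\text{and}\quad \Xi\gtr T^{1/2}.
\]
By \eqref{eq:mass} and Cauchy--Schwarz,
\[
\log\frac{\mu_+\mu_-(T_*)}{\mu_+\mu_-(0)}+C\gtr\int_0^{T_*}\frac{\mu\,dt}{d_++d_-}\gtr\frac\Xi L\gtr\frac{T^{1/2}}L .
\]
By Lemma \ref{lem:poly}, the left side is $\les L+\log(1/s)\les T^{1/4}$. This is a contradiction for large $T$. Hence $n=1$, and Theorem \ref{thm:dense} is proved. \qed

\begin{proof}[Proof of Corollary \ref{cor:generic}]
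Let $\mathcal U_n$ be the set of data in $\mathcal B$ for which there are $T_n>n$ and a ground state $\Omega_n$ such that the solution exists on $[0,nT_n]$ and satisfies the stated inequality. Since $\mathcal B$ embeds in $H^1$, this set is open. It contains $\cG$ by Theorem \ref{thm:criterion}, so it is dense by Theorem \ref{thm:dense}. The intersection of the $\mathcal U_n$ is the required set.
\end{proof}

\section{Concluding remarks}\label{sec:end}

The critical norm enters the proof when we flatten a zero, which changes a conserved slope by a finite amount at small cost. A $C^1$-small perturbation cannot do this. To prove that $\cG$ is dense in $C^\infty$, one has to exclude a stable competition between zeros with prescribed nonzero slopes. The instability results in \cite{GJ,PC} address the explicit examples with equal slopes.

Our perturbations have corners, which lie in $B^{3/2}_{2,\infty}$ but not in $H^{3/2}$. So the argument does not give density in $H^{3/2}$. We also use the zero mean in an essential way. For vorticity with mean $\bar m$, the force $F$ is replaced by $F-\frac12\bar m^2$, and the proof of Lemma \ref{lem:particle} no longer applies.

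\appendix
\section{Two technical lemmas}

\subsection{Proof of Lemma \ref{lem:F}}
By approximation we may assume that $\om$ is smooth. We describe a Hermitian form by the coefficient of $c_k\bar c_le^{i(k-l)x}$ for $l\le k$. Both $\|V\|^2$ and $\|\tilde V\|^2$ have coefficient $2l^2$. By \eqref{eq:DG}, the function $\frac12h^2-h_t-uh_x$ is real. Its nonpositive frequencies come only from $-uh_x$, and they agree with those of $F$. So it equals $F$.

The forms $F_{xx}+\frac12|h_x|^2$, $6\|\tilde V_x\|^2$ and $G$ have the coefficients
\begin{gather*}
2k^2l^2-2(k-l)^2l^2=24\int_0^l\nu(k-\nu)(l-\nu)\,d\nu=4kl^3-2l^4,\\
24\sum_{n=1}^ln(k-n)(l-n)=4kl^3-2l^4-4kl+2l^2 .
\end{gather*}
Since $|h|^2$ has coefficient $4kl$, the first identity in \eqref{eq:gram} follows. For the second, sum by parts in
\[
\Im\langle V,V_x\rangle=\sum_{n\ge1}(4n-2)\Re(\bar T_nS_n)=\sum_{n\ge1}(2n-1)\big(|S_{n-1}|^2-|S_n|^2-|T_n|^2\big).
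\]
The bound $N^2\les F$ follows from $c_ne^{inx}=T_n-T_{n+1}$. Finally,
\[
\frac1y\int_x^{x+y}h=\frac{2(e^{iy}-1)}y\sum_{n\ge1}T_n(x)e^{i(n-1)y}.
\]
The series has $H^{1/2}$ norm $\les F(x)^{1/2}$ in $y$, the prefactor is smooth, and $H^{1/2}\subset BMO$. \qed

\subsection{Proof of Lemma \ref{lem:stab}}
Let $\tilde M=M+(1+t)^{-2}$. Splitting the kernel of $H$ at a small scale gives
\[
\|h\|_{L^\infty}\les\tilde M\big(L+\log(e+\|\om_x\|_{L^2})\big).
\]
Since $D_t\om_x=\om H\om_x$, and $H$ has norm $\les p$ on $L^p$ for $p\ge2$, the quantity $z=\log(e+\|\om_x\|_{L^p})$ satisfies
\[
\dot z\les p^{-1}\tilde M(z+L)+pM .
\]
On $[0,t]$ we take $p=2K(t)$ and obtain $z\les Q$. This computation is justified by mollifying the data, and it proves the first two bounds.

For the last bound, let $\psi$ be the primitive of $\om^1-\om^2$ with mean zero. Then $\|\psi\|_{L^2}=\|u^1-u^2\|_{L^2}$. Writing \eqref{eq:DG} as $\om_t+(u\om)_x=-\Im(h\cdot h)$, we find, up to a function of time,
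\[
\psi_t+u^1\psi_x+\om^2(u^1-u^2)=-\partial_x^{-1}\Im\big((h^1+h^2)(h^1-h^2)\big),
\]
where superscripts label the solutions. If $w$ is holomorphic and vanishes at the center of the disc, then $\|\partial_x^{-1}w\|_{L^2}^2\asymp\int_{|z|<1}|w|^2(1-|z|)\,dA$. By the maximum principle, the right side above therefore has $L^2$ norm $\les\|h^1+h^2\|_{L^\infty}\|\psi\|_{L^2}$. Pairing the equation with $\psi$ completes the proof. \qed

\end{document}
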